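# Distortion and automatic continuity in groups of conservative diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irrational rotation of $S^2$ is distorted in a finitely generated group of smooth area-preserving diffeomorphisms. This answers a question of Franks and Handel. More generally, we prove distortion theorems for recurrent and almost reducible Hamiltonian or exact volume-preserving diffeomorphisms of closed manifolds. The same method shows that every action of these groups by smooth diffeomorphisms on a closed manifold is continuous, and that they cannot act nontrivially in smaller dimension.

## 1. Introduction

Write $|g|_S$ for word length with respect to a finite set $S$. An element $f$ of infinite order in a group $G$ is *distorted* if $|f^q|_S/q\to0$ for some finite $S\subset G$ with $f\in\langle S\rangle$. The limit, called the stable length, always exists.

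Throughout, $M$ is a closed connected manifold of dimension $d\ge2$ carrying a form $\Omega$. We treat two cases together.

- **(S)** $\Omega$ is symplectic and $G=\mathrm{Ham}(M,\Omega)$.
- **(V)** $d\ge3$, $\Omega$ is a volume form, and $G$ is the group of exact volume-preserving diffeomorphisms, that is, the kernel of the flux on the identity component.

All diffeomorphisms and all limits are $C^\infty$. For $M=S^2$, the group $G$ consists of all diffeomorphisms preserving area and orientation.

### Previous results

Polterovich [Po] showed that the Hamiltonian group of a surface of genus at least two has no distorted elements. Franks and Handel [FH] showed that a distorted area-preserving diffeomorphism of $S^2$ has at most two periodic points. At the end of their introduction they asked:

> Is an irrational rotation of $S^2$ distorted in $\mathrm{Diff}(S^2)$ or area preserving diffeomorphisms of $S^2$?

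Calegari and Freedman [CF] answered the first half positively. Avila [Av] for the circle, and Militon [Mi] in general, proved that recurrent elements of infinite order are distorted in $\mathrm{Diff}_0(M)$. Eynard-Bontemps and Militon [EM] proved that an element is distorted in $\mathrm{Diff}_0(M)$ if its conjugates accumulate on a distorted element. These constructions place infinitely many disjoint copies of a fixed ball in $M$, so they cannot preserve volume. To my knowledge, the area-preserving half of the question has remained open.

Hurtado [Hu] used Militon's construction to prove that homomorphisms between full diffeomorphism groups of closed manifolds are continuous. He deduced that nontrivial ones cannot lower dimension, answering a question of Ghys. Chen and Mann [CM] went on to classify the orbits of such actions. For conservative groups, *isomorphisms* were classified by Banyaga (see [Ba2]), but I know of no earlier analogue of Hurtado's theorems.

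### New results

Call $f$ *recurrent* if $f^{q_n}\to1$ for some $q_n\to\infty$. Call it *aperiodic* if its periodic points have measure zero.

**Theorem A.** *Let $f\in G$ be recurrent and aperiodic, and let $\tau:\mathbb N\to\mathbb R$ tend to infinity. There is a finite set $S\subset G$ containing $f$ such that $|f^q|_S\le\tau(q)$ for infinitely many $q$. In particular, $f$ is distorted in $G$.*

*Thus every irrational rotation of $S^2$ is distorted in the group of smooth area-preserving diffeomorphisms.*

The theorem applies to every infinite-order element of a compact subgroup of $G$. On $S^2$ it applies to every recurrent element of infinite order, since such an element has exactly two periodic points [KP]. I do not know whether aperiodicity can be replaced by infinite order in general.

**Theorem B.** *Let $f\in G$. Suppose that $h_nf^{q_n}h_n^{-1}\to g$, where $h_n\in G$, $q_n\to\infty$, and $g$ is aperiodic. Then $f$ is distorted in $G$.*

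*In particular, in case (S), every infinite-order element whose conjugates in $G$ accumulate on an isometry of a Riemannian metric is distorted in $G$.*

A *length function* is a nonnegative, symmetric, subadditive function on a group, vanishing at the identity. No measurability is assumed.

**Theorem C.** *Every length function on $G$ is bounded on a neighbourhood of the identity.*

**Theorem D.** *Let $N$ be a closed connected manifold. Every homomorphism $\Phi:G\to\mathrm{Diff}^\infty(N)$ is continuous. If $\Phi$ is nontrivial, then $\dim N\ge\dim M$. In the case of equality, there is a smooth finite covering $\pi:N\to M$ with $\pi\circ\Phi(g)=g\circ\pi$ for all $g\in G$.*

### Method

We start from the scheme of [EM], which builds on [CF, Av, Mi]. Local perfection allows a sequence of very small diffeomorphisms to be stored in finitely many generators, and conjugation does not affect stable length.

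When volume is preserved, the space available for storage is finite. We therefore measure how much volume a sequence needs, and show that it needs no more than the volume of its support. Rokhlin towers then make the required volume arbitrarily small. This bookkeeping is inspired by the cost of measured equivalence relations of Levitt and Gaboriau.

The form of local perfection we need follows from the Baire category theorem. Edtmair [Ed] has proved a smooth local perfection theorem for Hamiltonian groups, which we do not use. The compactness step in Theorem D follows Hurtado's strategy.

## 2. Preliminaries

A *potential* is a function in case (S) and a $(d-2)$-form in case (V). It defines a vector field by $\iota_{X_H}\Omega=dH$. These fields form a Fréchet Lie algebra $\mathfrak g$.

A time-dependent potential $H=(H_t)_{t\in[0,1]}$ generates an isotopy $\phi_H^t$, and $G$ consists of the maps $\phi_H=\phi_H^1$. Time-dependent potentials form a Polish group under
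$$(H\#K)_t=H_t+(\phi_H^t)_*K_t,$$
and $H\mapsto\phi_H$ is a continuous homomorphism. The potentials supported in a given closed set form a closed subgroup.

Put $\mathrm{Cal}(H)=\int_0^1\!\int_MH_t\,d\mathrm{vol}\,dt$ in case (S), and $\mathrm{Cal}=0$ in case (V). This is a continuous homomorphism. A *cell* is an open subset of $M$ diffeomorphic to $\mathbb R^d$. For a cell $U$, let
$$G_U=\{\phi_H: H\text{ has compact support in }U,\ \mathrm{Cal}(H)=0\}.$$

We use the following known results.

1. **Simplicity** (Banyaga, Thurston; [Ba1], [Ba2, Chapters 4–5]). The groups $G$ and $G_U$ are nonabelian and simple, hence perfect.
2. **Flux.** The fluxes of loops of $\Omega$-preserving diffeomorphisms form a discrete group. Consequently $G$ is closed in $\mathrm{Diff}(M)$, hence Polish. In case (S) this is Ono's theorem [On]. In case (V), the flux of a loop is Poincaré dual to $\mathrm{vol}(M)$ times an integral class.
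3. **Category** [Ke]. If $E$ is a nonmeagre analytic subset of a Polish group, then $EE^{-1}$ is a neighbourhood of the identity (Pettis). A homomorphism of Polish groups with analytic graph is continuous.
4. **Trotter's formula.** For vector fields on a closed manifold, $(\phi_X^{t/n}\phi_Y^{t/n})^n\to\phi_{X+Y}^t$. Convergence in $C^\infty$ follows by applying the usual formula on jet bundles.

**Cubes.** Fix a convex chart in which $\Omega$ is standard and volume is Lebesgue measure. In case (S), let $x_1,x_2$ be conjugate coordinates. Write $Q_r=(-r,r)^d$, and fix $r_0$ such that $\overline{Q_{10r_0}}$ lies in the chart.

A *cube* is a set $Q=g(Q_r)$ with $r\le r_0$ and a specified $g\in G$. Put $\lambda Q=g(Q_{\lambda r})$ for $\lambda\le10$. The group $G$ is transitive on $M$, and it realizes translations between compact subsets of the chart. Elementary measure theory therefore gives:

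- **Filling.** Any open set can be filled, up to arbitrarily small measure, by finitely many cubes of one arbitrarily small size, with disjoint closures inside it.
- **Covering.** Any compact set $K$ can be covered by finitely many cubes with connected union and total volume arbitrarily close to $\mathrm{vol}(K)$.

For connectedness, join the cubes of an initial cover by smooth arcs. These have measure zero, so they can be covered with negligible additional volume.

**Lemma 1.** *Let $C$ be a finite, possibly empty, union of disjoint smooth closed balls. Suppose that $g_n\to1$ in $G$, and that all $g_n$ are the identity on a fixed neighbourhood of $C$. Then, for large $n$, we can write $g_n=\phi_{H_n}$ with $H_n\to0$ and $\mathrm{Cal}(H_n)=0$. Moreover, $H_{n,t}$ can be taken constant on each ball of $C$ in case (S), and zero on $C$ in case (V).*

*Proof.* Enlarge the balls slightly to obtain $C'$. Join $1$ to $g_n$ by the geodesic isotopy $a_t$, with generating field $Y_t$. This isotopy is stationary on $C'$. Put $\beta_t=\int_0^ta_s^*\iota_{Y_s}\Omega\,ds$. Since $d\beta_1=0$,
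$$a_t^*\Omega-\Omega=d(\beta_t-t\beta_1).$$
This primitive vanishes on $C'$ and for $t=0,1$. Moser's method therefore gives an $\Omega$-preserving isotopy from $1$ to $g_n$, stationary on $C'$ and tending to the constant isotopy as $n\to\infty$.

Its flux belongs to the flux group and tends to zero, so it vanishes for large $n$. Represent a basis of $H^{\deg\Omega-1}(M;\mathbb R)$ by closed forms vanishing on $C'$. Compose the isotopy with the flows of their $\Omega$-dual fields so as to cancel the flux up to each time $t$. The endpoints do not change, and the generating fields now belong to $\mathfrak g$.

Hodge theory supplies potentials $H_n\to0$, which are closed on $C'$. In case (S), subtract a constant to obtain $\mathrm{Cal}(H_n)=0$. In case (V), subtract $d(\chi PH_{n,t})$, where $P$ is the Poincaré homotopy operator on $C'$ and $\chi$ is a cutoff supported in $C'$ and equal to $1$ near $C$. ∎

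**Lemma 2 (fragmentation).** *Let cubes $Q^1,\dots,Q^m$ have connected union containing a compact set $K$. Let $H_n\to0$ be supported in $K$, with $\mathrm{Cal}(H_n)=0$. For large $n$,*
$$H_n=H_n^1\#\cdots\#H_n^m,$$
*where $H_n^j\to0$ is supported in $Q^j$ and $\mathrm{Cal}(H_n^j)=0$.*

*Proof.* A partition of unity gives $H_n=\sum_jP_n^j$, where $P_n^j\to0$ is supported in a fixed compact subset of $Q^j$. We can arrange $\mathrm{Cal}(P_n^j)=0$ by transferring multiples of fixed bump functions in the overlaps, along a spanning tree of the intersection graph.

Put $S_n^j=\sum_{i\le j}P_n^i$ and $H_n^j=(S_n^{j-1})^{-1}\#S_n^j$, with the inverse taken for $\#$. Then
$$H_{n,t}^j=(\phi^t_{S_n^{j-1}})^*P_{n,t}^j,$$
which has the required properties for large $n$. ∎

In particular, if finitely many cubes $Q^j$ cover $M$, the groups $G_{Q^j}$ generate an open subgroup of the connected group $G$. Hence they generate $G$.

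## 3. A locally dense finitely generated group

For a subgroup $\Gamma\le G$, let $\Gamma_U$ consist of its elements with compact support in $U$.

**Lemma 3.** *There is a finitely generated dense subgroup $\Gamma\le G$ such that $G_U\subset\overline{\Gamma_U}$ for every cell $U$.*

*Proof.* **Density.** If $L\le G$ is closed, the fields whose flows lie in $L$ form a closed Lie algebra $\mathfrak l$. Indeed, Trotter's formula gives closure under sums, and differentiating the conjugation action gives closure under brackets.

The polynomial fields preserving the standard form $\Omega$ are generated, as a Lie algebra, by those of degree at most two. To see this, recall that the homogeneous fields of each degree form an irreducible module under the linear fields, and note that $[x_1^2\partial_2,x_2^k\partial_1]\ne0$.

Fix a cube $Q$. Extend a basis of these fields of degree at most two from $2Q$ to elements of $\mathfrak g$, by cutting off their potentials. Let $L$ be the closed group generated by their time-$1$ and time-$\sqrt2$ maps and by one nontrivial element of $G_Q$.

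Let $H$ be an autonomous potential supported in $Q$. Approximating $H$ by polynomials gives $X_k\in\mathfrak l$ converging to $X_H$ on $2Q$. Their time-one maps converge to $\phi_H$ on $\overline Q$. Hence, for $a\in L\cap G_Q$,
$$\phi_Ha\phi_H^{-1}=\lim_k\phi_{X_k}^1a\phi_{X_k}^{-1}\in L.$$
By simplicity, such maps $\phi_H$ with $\mathrm{Cal}(H)=0$ generate $G_Q$. Thus $L\cap G_Q$ is a nontrivial normal subgroup of $G_Q$, and $L\supset G_Q$. Doing this for a finite cover of $M$ gives a finitely generated dense subgroup of $G$.

**Small supports.** Let $D$ be the closed coordinate ball of radius $r_0$. Add to the generators a smooth twist $c$ that rotates the sphere $|x|=s$ through an angle $\theta(s)$, where $0<\theta(s)<1$ for $s<r_0$ and $\theta(s)=0$ otherwise. Rotation means multiplication by $e^{i\theta}$ in case (S), and rotation of the $(x_1,x_2)$-plane in case (V). Then $c\in G$ and $\operatorname{supp}c=D$. Call the resulting group $\Gamma$.

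Choose $\gamma\in\Gamma$ very close, on $D$, to translation by $(2r_0-\varepsilon)e_1$, and put $c'=\gamma c\gamma^{-1}$. The set $I=D\cap\gamma D$ has nonempty interior and lies close to $p=r_0e_1$. The $c$-orbit of an interior point of $I$ has diameter at least $r_0$. Thus $c$ does not preserve $I$, so $[c,c']\ne1$.

The support of this commutator is contained in $I\cup cI\cup c'I$, which shrinks to $p$ as $\varepsilon\to0$. By density and transitivity, every nonempty open set therefore supports a nontrivial element of $\Gamma$.

**Local density.** Let $U$ be a cell and choose $1\ne b\in\Gamma_U$. Density shows that $aba^{-1}\in\overline{\Gamma_U}$ for all $a\in G_U$. The group generated by these conjugates meets $G_U$ in a normal subgroup of $G_U$. This intersection contains all $[a,b]$ with $a\in G_U$. Such a commutator is nontrivial if $a\ne1$ has support displaced by $b$. Simplicity finishes the proof. ∎

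Fix this group $\Gamma$ and a finite generating set $S_0$.

## 4. Local perfection and storage

**Lemma 4.** *There is an integer $\nu$ with the following property. For every cube $Q$ and every open neighbourhood $\mathcal U$ of $1$ in $G$, there is a finite set $A\subset\Gamma_{2Q}$ such that every sufficiently small $H$ supported in $\overline Q$ with $\mathrm{Cal}(H)=0$ satisfies*
$$\phi_H=\prod_{i=1}^{\nu}[u_ia_i,v_ib_i].$$
*Here $a_i,b_i\in A$, and $u_i,v_i\in\mathcal U$ are supported in $\overline{2Q}$.*

*Proof.* Let $\mathcal P$ be the Polish group of potentials supported in $\overline Q$ with $\mathrm{Cal}=0$. Let $E_k\subset\mathcal P$ consist of those $H$ for which $\phi_H$ is a product of $k$ commutators in $G_{2Q}$. These sets cover $\mathcal P$, so some $E_k$ is nonmeagre. The same $k$ works for all cubes, because any two pairs $(2Q,Q)$ are related by a diffeomorphism multiplying $\Omega$ by a constant.

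Let $\mathcal V$ be the Polish space of elements of $\mathcal U$ supported in $\overline{2Q}$. Lemma 3 gives $G_{2Q}\subset\mathcal V\,\Gamma_{2Q}$. Since $\Gamma$ is countable, there are $a_i,b_i\in\Gamma_{2Q}$ such that the analytic set
$$E=\Big\{H\in\mathcal P:\phi_H=\prod_{i=1}^k[u_ia_i,v_ib_i]\text{ for some }u_i,v_i\in\mathcal V\Big\}$$
is nonmeagre. By Pettis's theorem, $E\#E^{-1}$ is a neighbourhood of zero. Take $\nu=2k$. ∎

A sequence $(w_n)$ is *elementary on the cube $Q$* if $w_n=\phi_{H_n}$, where $H_n\to0$ is supported in $\overline Q$ and $\mathrm{Cal}(H_n)=0$. The *volume* of a finite family of elementary sequences is the sum of the volumes of their cubes, with one term for each sequence.

**Proposition 5 (storage).** *There are numbers $\delta_k>0$, $k\ge1$, with the following property. For each $k$, let $\mathcal E_k$ be a finite family of elementary sequences of volume less than $\delta_k$. Then there are positive integers $L_k,m_k$ such that, for every choice of indices $n_k\ge m_k$, some finite set $S$ with $S_0\subset S\subset G$ satisfies*
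$$|w_{n_k}|_S\le L_k\qquad\text{for all }k\text{ and all }w\in\mathcal E_k.$$

The point is that $L_k$ is fixed before the indices are chosen.

*Proof.* Choose disjoint coordinate cubes $W_k\subset Q_{r_0}$, and put $\delta_k=40^{-d}\mathrm{vol}(W_k)$. Finitely many Euclidean cubes of total volume less than $2^{-d}\mathrm{vol}(W_k)$ can be packed in $W_k$: round their sides up to dyadic fractions of the side of $W_k$, and place them in decreasing order of size.

Apply this with twenty times the side lengths of the cubes $Q$ of $\mathcal E_k$. We obtain elements of $G$ that send the sets $\overline{10Q}$ to disjoint subsets of $W_k$, one for each sequence. By density, these elements can be chosen in $\Gamma$. Conjugating by them only changes the constants $L_k$.

We may therefore enumerate all the sequences as $w^1,w^2,\dots$, on cubes $Q^j$ for which the sets $10Q^j$ are pairwise disjoint and lie in the chart.

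Choose neighbourhoods $\mathcal U_j$ of $1$ such that every $u\in\mathcal U_j$ supported in $\overline{2Q^j}$ satisfies $\|u^{\pm1}-\mathrm{id}\|_{C^j}\le2^{-j}$ in the chart. Lemma 4 gives finite sets $A_j$.

Also choose $t_j\in\Gamma_{10Q^j}$ that displaces $\overline{2Q^j}$ from itself. To obtain it, cut off a translation, correct $\mathrm{Cal}$ by a bump function away from its path, and apply Lemma 3.

For $w^j\in\mathcal E_k$ and all sufficiently large $n_k$, Lemma 4 gives
$$w^j_{n_k}=\prod_{i=1}^{\nu}[u_{ij}a_{ij},v_{ij}b_{ij}].$$
The products $F_i=\prod_ju_{ij}$ and $F_i'=\prod_jv_{ij}$ converge in $G$. Set
$$S=S_0\cup\{F_i,F_i':1\le i\le\nu\}.$$

Write $x=u_{ij}a_{ij}$ and $y=v_{ij}b_{ij}$. On $10Q^j$, the maps $F_ia_{ij}$ and $F_i'b_{ij}$ agree with $x$ and $y$. Hence
$$[F_ia_{ij},t_j]=x\,(t_jx^{-1}t_j^{-1}).$$
This element is supported in $10Q^j$, and its second factor commutes with $x$ and $y$. Therefore
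$$\big[[F_ia_{ij},t_j],\,F_i'b_{ij}\big]=[x,y].$$
This bounds $|w^j_{n_k}|_S$ in terms of $\nu$ and the $S_0$-lengths of $t_j$ and of the elements of $A_j$. None of these depends on the chosen indices. ∎

## 5. Cost and support

Let $\mathcal G$ be the group of sequences in $G$, where two sequences are identified if they are eventually equal. Regard $G$ as the subgroup of constant sequences. Let $\mathcal G_0$ be the subgroup of sequences tending to $1$.

For a subgroup $\Lambda\le\mathcal G$ and $a\in\mathcal G$, define
$$\operatorname{cost}_\Lambda(a)=\inf\{\text{volume of }\mathcal E: a\in\langle\Lambda,\mathcal E\rangle\},$$
where $\mathcal E$ ranges over finite families of elementary sequences. Cost is subadditive. Note that $a\in\langle\Lambda,\mathcal E\rangle$ means that *one fixed word* represents $a_n$ for all large $n$.

Say that $a\in\mathcal G_0$ is *trivial at $x$* if there is a neighbourhood of $x$ on which $a_n$ is the identity for all large $n$. Let $\operatorname{supp}a$ be the closed set where this fails, and put $\|a\|=\mathrm{vol}(\operatorname{supp}a)$.

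Because all sequences in $\mathcal G_0$ tend to $1$, those trivial at $x$ form a normal subgroup. Denote the image of $a$ in the quotient by $[a]_x$, and call it the *germ* of $a$ at $x$. For $g\in G$, the germ $[gag^{-1}]_{gx}$ depends only on $g$ and $[a]_x$.

If $K$ is compact and $O\supset K$ is open, every $a\in\mathcal G_0$ has a *cutoff*: an element of $\mathcal G_0$ supported in $O$ with the same germs as $a$ along $K$. To construct it, multiply the potentials from Lemma 1 by a fixed cutoff function.

**Proposition 6.** *For every $a\in\mathcal G_0$, we have $\operatorname{cost}_\Gamma(a)\le\|a\|$.*

*Proof.* Lemma 2 and the covering property give
$$\operatorname{cost}_\Gamma\big((\phi_{H_n})_n\big)\le\mathrm{vol}(K)\tag{1}$$
whenever $H_n\to0$ is supported in the compact set $K$ and $\mathrm{Cal}(H_n)=0$.

Fix $\varepsilon>0$. Choose disjoint closed balls $C_1,\dots,C_m$ outside $\operatorname{supp}a$, with union $C$, such that $\mathrm{vol}(M\setminus C)<\|a\|+\varepsilon$. Write $a_n=\phi_{H_n}$ as in Lemma 1. In case (V), inequality (1) applied to $M\setminus\operatorname{int}C$ finishes the proof.

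In case (S), the function $H_{n,t}$ equals a constant $c_{i,n}(t)$ on $C_i$. We remove these constants using many copies of one tiny cube.

Choose $r$ with $m\,\mathrm{vol}(Q_r)<\varepsilon$, small enough that disjoint sets $\gamma_{ij}(\overline{Q_r})\subset\operatorname{int}C_i$ fill $C$ up to measure less than $\varepsilon$. By density, we may take $\gamma_{ij}\in\Gamma$. Choose a function $\sigma$ supported in $Q_r$, with integral zero, and equal to $1$ on an open set of nearly full measure in $Q_r$. Put
$$P_i=\sum_j\sigma\circ\gamma_{ij}^{-1},\qquad K_{n,t}=\sum_ic_{i,n}(t)P_i.$$
Then
$$\phi_{K_n}=\prod_{i,j}\gamma_{ij}\,\phi_{c_{i,n}\sigma}\,\gamma_{ij}^{-1}.$$
This expression involves only $m$ elementary sequences, each on $Q_r$. Its cost is therefore less than $\varepsilon$.

The potentials $H_n-K_n$ tend to zero and have $\mathrm{Cal}=0$. For a suitable choice of $\sigma$, they are supported in a fixed compact set of measure less than $\|a\|+3\varepsilon$. The isotopy of $K_n$ preserves each $P_i$ and each $H_{n,t}$, so
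$$H_n=K_n\#(H_n-K_n).$$
By (1), $\operatorname{cost}_\Gamma(a)\le\|a\|+4\varepsilon$. ∎

## 6. Distortion

We use Rokhlin's lemma in the following form. If $g\in G$ is aperiodic and $\delta>0$, there are an integer $\ell$, a compact set $B$ and an open set $O\supset B$ such that $O,gO,\dots,g^{\ell-1}O$ are disjoint and
$$\mathrm{vol}(O)<\delta,\qquad \mathrm{vol}\Big(M\setminus\bigcup_{i=0}^{\ell-1}g^iB\Big)<\delta.\tag{2}$$
To obtain this, take a sufficiently high measurable Rokhlin tower, shrink its base to a compact set, and then take a small neighbourhood.

### Proof of Theorem A

Let $a=(f^{q_n})_n\in\mathcal G_0$, with $q_n\to\infty$. Choose a tower (2) for $f$, and a cutoff $a'$ of $a$ along $B$, supported in $O$. Since $a$ commutes with $f$, the product
$$p=\prod_{i=0}^{\ell-1}f^ia'f^{-i}$$
has the same germ as $a$ at every point of $\bigcup_if^iB$. Thus $\|a'\|<\delta$ and $\|p^{-1}a\|<\delta$.

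Since $a\in\langle f,a',p^{-1}a\rangle$, Proposition 6 gives $\operatorname{cost}_{\langle\Gamma,f\rangle}(a)<2\delta$. As $\delta$ is arbitrary, this cost is zero.

For each $k$, choose a family $\mathcal E_k$ of volume less than $\delta_k$ with $a\in\langle\Gamma,f,\mathcal E_k\rangle$. Proposition 5 gives constants $L_k'$ such that, for any sufficiently large indices $n_k$, some finite set $S\ni f$ satisfies
$$|f^{q_{n_k}}|_S\le L_k'\qquad\text{for all }k.$$
Choose the indices so that $q_{n_k}$ increases and $\tau(q_{n_k})\ge L_k'$. ∎

**Example.** Joksimović and Seyfaddini [JS] prove that $d_{C^0}(h,1)\le C\sqrt{\gamma(h)}\,\|Dh\|$ for Hamiltonian $h$, where $\gamma$ is the spectral norm. They also prove that every exponentially Liouville Anosov–Katok pseudo-rotation $f$ satisfies, for every $c>0$, the bound $\gamma(f^q)<e^{-cq}$ for infinitely many $q$.

Each $C^r$ norm of $f^q$ grows at most exponentially, so interpolation shows that $f$ is recurrent. It has finitely many periodic points by definition. Hence all these pseudo-rotations are distorted in $G$.

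### Localization

For Theorem B we must also store conjugating maps. The next lemma makes this inexpensive.

**Lemma 7.** *Let $\Gamma\le\Lambda\le\mathcal G$ and $a\in\Lambda\cap\mathcal G_0$. Let $O\subset M$ be open and $\delta>0$. There is $b\in\mathcal G_0$ with $\operatorname{cost}_\Lambda(b)<\delta$ such that, outside a set of measure less than $\delta$,*
$$[b]_x=[a]_x\quad(x\in O),\qquad [b]_x=1\quad(x\notin O).$$

*Proof.* By filling $O$ with finitely many disjoint cubes and multiplying the results, we may assume that $O$ is a cube. Write $O=R\times R'$, where $R$ is the square in the first two coordinates. If $d=2$, then $R'$ is a point.

Choose a small round open disc $W_0\Subset R$ and put $W=W_0\times R'$. Choose a cutoff $v$ of $a$ along $\overline W$. We may arrange that $W\cup\operatorname{supp}v$ has measure less than $\delta/3$. The sequence $a'=v^{-1}a$ is trivial on $W$ and has the same germs as $a$ outside $\operatorname{supp}v$.

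Choose disjoint closed round discs $D_1,\dots,D_m\subset R\setminus\overline{W_0}$, each of area smaller than that of $W_0$, such that the sets $D_j\times R'$ fill $O\setminus W$ up to measure less than $\delta/3$.

For each $j$, choose an open topological disc $U_j\subset R$ containing $D_j\cup\overline{W_0}$, with arbitrarily little additional area. A thin neighbourhood of the two discs and a connecting arc will do. By Moser's theorem, a compactly supported Hamiltonian isotopy of $U_j$ sends $D_j$ into $W_0$. We can make its Calabi invariant zero by composing with a map supported away from the image of $D_j$.

Multiply its Hamiltonian by a cutoff on $R'$ equal to $1$ near a compact set $R''$ of nearly full measure. In case (V), also multiply by $dx_3\wedge\dots\wedge dx_d$. We obtain an element of $G_{U_j\times R'}$ sending $D_j\times R''$ into $W$. By Lemma 3, some $s_j\in\Gamma_{U_j\times R'}$ does the same.

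Put $b_j=a's_j^{-1}(a')^{-1}s_j$. It is trivial outside $U_j\times R'$, and it has the same germs as $a'$ on $D_j\times R''$. Choose the $U_j$ and $R''$ so that the sets
$$(U_j\times R')\setminus\big(W\cup(D_j\times R'')\big)$$
have total measure less than $\delta/3$. Then $b=b_1\cdots b_m$ has the required germs outside a set of measure less than $\delta$. Finally, $b\in\langle\Lambda,v\rangle$, so Proposition 6 gives $\operatorname{cost}_\Lambda(b)\le\|v\|<\delta$. ∎

### Proof of Theorem B

By density, we may assume $h_n\in\Gamma$. Put
$$\mathbf f=(h_nf^{q_n}h_n^{-1})_n,\qquad \Lambda=\langle\Gamma,g,\mathbf f\rangle,\qquad z=\mathbf fg^{-1}\in\mathcal G_0.$$
The sequences $a_i=g^i\mathbf f^{-i}$ belong to $\Lambda\cap\mathcal G_0$ and satisfy
$$a_{i+1}\,z\,(ga_i^{-1}g^{-1})=1.\tag{3}$$

Fix $\delta>0$ and a tower (2) for $g$. Apply Lemma 7 to each pair $(a_i,g^iO)$ with parameter $\delta/\ell$, and multiply the results. This gives $b\in\mathcal G_0$ with $\operatorname{cost}_\Lambda(b)<\delta$, and a set $Z$ of measure less than $\delta$, such that $[b]_x=[a_i]_x$ on $g^iO\setminus Z$.

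Define
$$e=b\,\mathbf f\,b^{-1}g^{-1}=b\,z\,(gb^{-1}g^{-1}).$$
By (3), $e$ is trivial on $\bigcup_{i=1}^{\ell-1}g^iO\setminus(Z\cup gZ)$. Hence $\operatorname{cost}_\Gamma(e)\le\|e\|<4\delta$.

For each $k$, carry this out with $\delta=\delta_k/5$. We obtain $b^k,e^k$ and a family $\mathcal E_k$ of volume less than $\delta_k$ with
$$b^k\in\langle\Lambda,\mathcal E_k\rangle,\qquad e^k\in\langle\Gamma,\mathcal E_k\rangle.$$

Apply Proposition 5, and add $f$ and $g$ to the resulting set $S$. For sufficiently large indices $n_k$, we have $b^k_{n_k}\in\langle S\rangle$ and $|e^k_{n_k}|_S\le L_k'$, where $L_k'$ is independent of the indices. Thus $f^{q_{n_k}}$ is conjugate **within $\langle S\rangle$** to $e^k_{n_k}g$. Stable length is homogeneous and invariant under conjugation, so
$$\lim_{q\to\infty}\frac{|f^q|_S}{q}\le\frac{L_k'+1}{q_{n_k}}\qquad\text{for all }k.$$
Choose the indices so that the right side tends to zero. The element $f$ has infinite order, since otherwise $g$ would have finite order. So $f$ is distorted.

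For the last assertion, suppose that $f$ is Hamiltonian of infinite order and that $h_nfh_n^{-1}\to g$, an isometry. If $g^m=1$ for some $m\ge1$, then Lemma 1 and conjugation invariance show that $f^m$ has Hofer norm zero. This contradicts the nondegeneracy of that norm [LM].

Thus $g$ is an isometry of infinite order. It is recurrent because the isometry group is compact. It is aperiodic because nontrivial isometries have fixed sets of measure zero. Choose $q_n\to\infty$ with $g^{q_n}\to g$. A diagonal choice of conjugators gives the hypothesis of the first assertion. ∎

## 7. Length functions and actions

### Proof of Theorem C

Suppose that a length function $\lambda$ is unbounded near $1$. Choose $a\in\mathcal G_0$ with $\lambda(a_n)\to\infty$.

For each $k$, Lemmas 1 and 2 write $a$ as a finite product of elementary sequences, each on a cube of volume less than $\delta_k$. The function $\lambda$ is unbounded along one of these sequences, say $w^k$.

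Apply Proposition 5 with $\mathcal E_k=\{w^k\}$, choosing $n_k$ so that $\lambda(w^k_{n_k})>kL_k$. The resulting finite set $S$ satisfies
$$kL_k<\lambda(w^k_{n_k})\le L_k\max_{s\in S}\lambda(s)$$
for all $k$. This is impossible. ∎

### Proof of Theorem D: continuity

First, every finite-dimensional linear representation of $G$ is trivial. Otherwise it would be faithful, by simplicity. For disjoint cells $U_1,U_2,\dots$, the centralizers in $G$ of $G_{U_1}\cdots G_{U_k}$ strictly decrease with $k$. But a decreasing chain of centralizers in a matrix algebra stabilizes.

For $h\in\mathrm{Diff}(N)$, let
$$\lambda_r(h)=\log\max\big(\|h^*\|,\|(h^{-1})^*\|\big),$$
using operator norms on $C^r(N)$. These are length functions. By Arzelà–Ascoli, a set on which all of them are bounded is relatively compact in $\mathrm{Diff}(N)$.

Apply Theorem C to each $\lambda_r\circ\Phi$. It follows that $\{\Phi(g_n)\}$ is relatively compact whenever $g_n\to1$. Its limit points lie in
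$$A=\bigcap_{\mathcal U}\overline{\Phi(\mathcal U)},$$
where $\mathcal U$ ranges over the neighbourhoods of $1$ in $G$. The set $A$ is a subgroup normalized by $\Phi(G)$, and the same bounds show that it is compact. It preserves an averaged Riemannian metric, so it is a compact Lie group.

By the first paragraph, $G$ acts trivially on the Lie algebra of $A$ and on the finite group $A/A^0$. The automorphisms of $A$ that are trivial on both $A^0$ and $A/A^0$ form an abelian group. Since $G$ is perfect, $\Phi(G)$ centralizes $A$. Thus $A$ is central in $\overline{\Phi(G)}$.

Suppose $a_n\to a$ and $b_n\to b$. Every subsequence has a further subsequence along which $\Phi(a_n)\to\Phi(a)z$ and $\Phi(b_n)\to\Phi(b)z'$, with $z,z'\in A$. These central factors cancel in commutators. Hence $(a,b)\mapsto\Phi([a,b])$ is continuous.

Since $G$ is perfect, the graph of $\Phi$ is therefore a countable union of continuous images of the spaces $G^{2k}$. It is analytic, so $\Phi$ is continuous. ∎

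The remaining assertions use a lemma of the classical Shanks–Pursell and Omori type. We include a proof. Write $\mathfrak g_x=\{X\in\mathfrak g:X(x)=0\}$, which has codimension $d$.

**Lemma 8.** *Every proper closed subalgebra $\mathfrak h\subset\mathfrak g$ of finite codimension is contained in some $\mathfrak g_x$.*

*Proof.* Let $V\ne0$ be the finite-dimensional space of continuous functionals annihilating $\mathfrak h$. Through $H\mapsto X_H$, regard its elements as distributional functions in case (S), and as distributional $2$-forms in case (V).

The algebra $\mathfrak h$ acts on $V$ by Lie derivatives. The kernel $\mathfrak k$ of this action has finite codimension in $\mathfrak g$. Let $Z$ be the set of points where $\mathfrak k$ fails to realize all $1$-jets of fields in $\mathfrak g$. Jets at distinct points can be prescribed independently, so $Z$ is finite.

Let $T\in V$. Near any point outside $Z$, the algebra $\mathfrak k$ contains a frame. The equations $\mathcal L_XT=0$ for $X\in\mathfrak k$ express all first derivatives of $T$ linearly in terms of $T$. Hence $T$ is smooth there.

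In case (S), it follows that $T$ is constant on $M\setminus Z$. In case (V), each value $T(x)$ with $x\notin Z$ is invariant under $\mathfrak{sl}(T_xM)$, and so vanishes because $d\ge3$. Thus a globally smooth element of $V$ is zero; in case (S), use that it annihilates constant potentials.

The union $\Sigma$ of the singular supports of the elements of $V$ is consequently finite and nonempty. For $X\in\mathfrak h$, the operator $\mathcal L_X$ preserves the finite-dimensional space $V$, so the flow of $X$ preserves $V$ too. This flow preserves $\Sigma$ and hence fixes it pointwise. ∎

### Proof of Theorem D: dimension and coverings

For $X\in\mathfrak g$, the continuous one-parameter group $\Phi(\phi_X^t)$ is a smooth flow [MZ, Chapter V]. Let $\theta(X)$ be its generator.

Trotter's formula shows that $\theta$ is linear. Continuous dependence of flows on their fields shows that its graph is closed, so $\theta$ is continuous. Differentiating $\theta(g_*X)=\Phi(g)_*\theta(X)$ along flows shows that it is a Lie algebra homomorphism.

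Suppose that $\Phi$ is nontrivial, and let $N'$ be the nonempty open set of points not fixed by all of $\Phi(G)$. Flows generate $G$, by simplicity. Thus, for $y\in N'$,
$$\mathfrak h_y=\{X:\theta(X)(y)=0\}$$
is a proper closed subalgebra of codimension at most $\dim N$. Lemma 8 gives $\dim N\ge d$.

Now assume $\dim N=d$. Then $\mathfrak h_y=\mathfrak g_{\pi(y)}$ for a unique point $\pi(y)$. The map $\pi:N'\to M$ is equivariant, hence surjective.

Fix $x\in M$. Choose $X_1,\dots,X_d\in\mathfrak g$ forming a frame at $x$, and put $g_t=\phi_{X_1}^{t_1}\cdots\phi_{X_d}^{t_d}$. For each $y\in\pi^{-1}(x)$, the maps $t\mapsto g_tx$ and $t\mapsto\Phi(g_t)y$ are local charts matched by $\pi$. So $\pi$ is a local diffeomorphism. By equivariance, $(t,y)\mapsto\Phi(g_t)y$ trivializes $\pi$ over a neighbourhood of $x$. Hence $\pi$ is a covering.

Suppose that $\pi^{-1}(x)$ is infinite. It then accumulates at a point $z\in N\setminus N'$. Choose $X\in\mathfrak g_x$ whose linearization at $x$ has eigenvalue $1$. At every point of the fibre, $\theta(X)$ vanishes and its linearization has eigenvalue $1$. By continuity, the same holds at $z$. This is impossible, because the derivative representation of $G$ at the global fixed point $z$ is trivial.

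The covering is therefore finite. So $N'$ is compact as well as open, and $N'=N$. ∎

## References

- **[Av]** A. Avila, *Distortion elements in $\mathrm{Diff}^\infty(\mathbb R/\mathbb Z)$*, arXiv:0808.2334.
- **[Ba1]** A. Banyaga, *Sur la structure du groupe des difféomorphismes qui préservent une forme symplectique*, Comment. Math. Helv. 53 (1978).
- **[Ba2]** A. Banyaga, *The Structure of Classical Diffeomorphism Groups*, Kluwer, 1997.
- **[CF]** D. Calegari and M. Freedman, *Distortion in transformation groups*, Geom. Topol. 10 (2006).
- **[CM]** L. Chen and K. Mann, *Structure theorems for actions of homeomorphism groups*, arXiv:1902.05117.
- **[Ed]** O. Edtmair, *Smooth perfectness of Hamiltonian diffeomorphism groups*, preprint, 2025.
- **[EM]** H. Eynard-Bontemps and E. Militon, *Almost reducibility, distortion and local perfection for diffeomorphisms of one-manifolds*, arXiv:2507.13770.
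- **[FH]** J. Franks and M. Handel, *Distortion elements in group actions on surfaces*, Duke Math. J. 131 (2006); arXiv:math/0404532.
- **[Hu]** S. Hurtado, *Continuity of discrete homomorphisms of diffeomorphism groups*, Geom. Topol. 19 (2015).
- **[JS]** D. Joksimović and S. Seyfaddini, *A Hölder-type inequality for the $C^0$ distance and Anosov–Katok pseudo-rotations*, arXiv:2207.11813.
- **[Ke]** A. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
- **[KP]** B. Kolev and M.-C. Pérouème, *Recurrent surface homeomorphisms*, Math. Proc. Cambridge Philos. Soc. 124 (1998).
- **[LM]** F. Lalonde and D. McDuff, *The geometry of symplectic energy*, Ann. of Math. 141 (1995).
- **[Mi]** E. Militon, *Éléments de distorsion du groupe des difféomorphismes isotopes à l'identité d'une variété compacte*, arXiv:1005.1765.
- **[MZ]** D. Montgomery and L. Zippin, *Topological Transformation Groups*, Interscience, 1955.
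- **[On]** K. Ono, *Floer–Novikov cohomology and the flux conjecture*, Geom. Funct. Anal. 16 (2006).
- **[Po]** L. Polterovich, *Growth of maps, distortion in groups and symplectic geometry*, Invent. Math. 150 (2002).
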